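\documentclass[12pt]{article}
\usepackage[a4paper,margin=20mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}
\newtheorem{Co}{Corollary}
\newtheorem{Prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{Dfi}{Definition}
\newtheorem{Rm}{Remark}
\newtheorem{oq}{Open problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\bh}{\mathbf h}

\begin{document}
\title{Smooth Hamiltonian stationary surfaces\\ in prescribed homology classes}
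\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract: }{\it An integral homology class of a K\"ahler surface is shown to contain a smooth, closed, immersed Hamiltonian stationary Lagrangian surface if and only if the K\"ahler class and the first Chern class vanish on it. Every mod $2$ class contains an embedded one. These surfaces have no branch points and no Schoen--Wolfson singularities, and they exist in any neighbourhood of a given closed connected Lagrangian surface. In $\C^2$, all but finitely many of the closed surfaces that admit a Lagrangian embedding admit a Hamiltonian stationary one.}
\medskip

\noindent{\bf Math. Class.} 53D12, 53C42, 58E12, 58E20

\section{Introduction}
\subsection{Hamiltonian stationary surfaces with and without point singularities}

Let $(M,\om,J,g)$ be a K\"ahler surface. An immersion $f:\Sigma\to M$ of a real surface is {\it Lagrangian} if $f^*\om=0$. Following Oh \cite{Oh}, it is {\it Hamiltonian stationary} if it is critical for the area under Hamiltonian variations. If $\vec H$ is the mean curvature vector and $\sigma:=g(\vec H,J\,\cdot\,)$, the Euler--Lagrange equation is
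\begin{equation}\label{HS}
d^*\sigma=0\quad\text{on }\Sigma .
\end{equation}
For an oriented surface in $\C^2$ or in a Calabi--Yau surface one has $\sigma=d\theta$, where $e^{i\theta}$ is the Lagrangian angle. Equation \eqref{HS} then says that $e^{i\theta}$ is an $S^1$-harmonic map.

Schoen and Wolfson \cite{SW} looked for solutions of \eqref{HS} in given homology classes by minimizing the area. They proved that, for closed $M$, the group of classes annihilated by $\om$ is generated by minimizers which are branched immersions outside finitely many conical points. At such a point the Lagrangian angle winds like $z/|z|$ or its conjugate. On a class where $c_1(M)$ does not vanish, singularities are forced by topology. Every other class annihilated by $\om$ contains smooth Lagrangian immersions, by the theorem of Gromov and Lees, but Wolfson \cite{Wo} showed that minimizers can still be singular.

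Much of the later work concerns these singularities. Gaia and Rivi\`ere \cite{GR} introduced a renormalized energy for $S^1$-harmonic maps with point singularities in order to treat them variationally. Gaia, Orriols and Rivi\`ere \cite{GOR} constructed surfaces with several conical points. Pigati and Rivi\`ere \cite{PR} developed a min-max theory, whose solutions may have the same singularities. Gaia, Li and Orriols \cite{GLO} proved that all the stable cones are minimizing.

This leaves a basic question: {\it if a homology class contains a smooth Lagrangian surface, does it contain a smooth solution of \eqref{HS}?} The smooth closed solutions known to us are of two kinds. The first kind comes from special geometry (calibrations, symmetries, integrable systems \cite{HR}) or from perturbations of it \cite{BR,LR}. The second kind consists of the small Lagrangians of Joyce, Lee and Schoen \cite{JLS} and of Butscher and Corvino \cite{BC}. By \cite{JLS} these exist in every closed $M$, but they lie in small balls and are null-homologous.

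\subsection{Main results}

The answer to the question is yes, for every K\"ahler metric.

\begin{Th}\label{th1}
Let $M$ be a connected K\"ahler surface, not necessarily compact or complete, and let $L\to M$ be a Lagrangian immersion of a closed surface.
\begin{enumerate}
\item[a)] If $L$ is oriented, there is a sequence of smooth, closed, connected, oriented, immersed Hamiltonian stationary Lagrangian surfaces $\Sigma_k$ with $[\Sigma_k]=[L]$ in $H_2(M,\Z)$.
\item[b)] If $L$ is embedded, there is a sequence of smooth, closed, connected, embedded Hamiltonian stationary Lagrangian surfaces $\Sigma_k$ with $[\Sigma_k]=[L]$ in $H_2(M,\Z_2)$.
\end{enumerate}
In both cases $\chi(\Sigma_k)\to-\infty$, every point of $M$ is a limit of points of $\Sigma_k$, and suitable domains in $\Sigma_k$ converge to $L$ as varifolds.
\end{Th}

One may replace $M$ by any connected neighbourhood of $L$. Hence every closed connected embedded Lagrangian surface is a Hausdorff limit of embedded Hamiltonian stationary ones in the same mod $2$ class. The homological existence problem for \eqref{HS} has the following solution.

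\begin{Co}\label{co1}
Let $M$ be a connected K\"ahler surface.
\begin{enumerate}
\item[a)] A class $\alpha\in H_2(M,\Z)$ contains a smooth, closed, immersed Hamiltonian stationary Lagrangian surface if and only if $[\om](\alpha)=c_1(M)(\alpha)=0$.
\item[b)] Every class in $H_2(M,\Z_2)$ contains a smooth, closed, embedded Hamiltonian stationary Lagrangian surface.
\end{enumerate}
The representatives can be taken connected and of infinitely many topological types.
\end{Co}

Even in $\C^2$ we know of no earlier closed embedded examples other than tori. The closed connected surfaces with a Lagrangian embedding in $\C^2$ are the torus and the non-orientable surfaces with $\chi=-4k$, $k\ge1$ (see \cite{Gi,Au,Sh,Ne}).

\begin{Th}\label{th2}
There is $k_0$ such that, for every $k\ge k_0$, the closed connected non-orientable surface of Euler characteristic $-4k$ has a Hamiltonian stationary Lagrangian embedding in $\C^2$.
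\end{Th}

\begin{Rm}
In a Calabi--Yau surface, Corollary \ref{co1} a) applies to every class annihilated by $\om$. The Lagrangian angle of our surfaces is then a smooth $S^1$-harmonic map. In the Hodge decomposition $d\theta=*da+db+\mathfrak h$ of \cite{GR} only the harmonic form $\mathfrak h$ survives, and the Willmore energy is finite without renormalization.
\end{Rm}

\begin{Rm}
The surfaces $\Sigma_k$ have large area. Theorem \ref{th1} is an existence result for critical points and says nothing about the regularity of minimizers.
\end{Rm}

\subsection{The method}

The surface $L$ is not an approximate solution of \eqref{HS}, so its error has to be absorbed. We fill a large domain of $M$ with a connected framework of about $\ep^{-4}$ Clifford tori of radius $\ep$, and replace every intersection point by a neck. There are three ingredients.

The first is a neck that joins two sheets with {\it different} Lagrangian angles. Along it the angle varies linearly with a small slope $c$, and the tangent planes spiral. On the two sheets the neck acts as a pair of point sources $\pm2\pi c$ in \eqref{HS}. Embeddedness prescribes the sign of $c$.

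The second is a finite family of tori in $\C^2$ that is rigid under this sign constraint.

The third is a Korn inequality. It shows that the framework absorbs, with small values of $c$, both the error of $L$ and the errors caused by the curvature of $M$.

Connected sums of special Lagrangians of equal angle along Lawlor necks were constructed by Butscher \cite{Bu1}, Lee \cite{Le} and Joyce \cite{Jo}. The closest work for equation \eqref{HS} is Butscher's equivariant gluing of contact stationary Legendrians in spheres \cite{Bu2}. The spirals used below are equivariant solutions of the type studied by Anciaux and Castro \cite{AC}. Our treatment of the small tori modulo the kernel follows \cite{JLS}. The use of balancing conditions in gluing goes back to Kapouleas \cite{Ka}, and the duality between one-sided rigidity and signed stresses comes from the theory of tensegrity frameworks \cite{RW}.

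\begin{oq}
Let $M$ be closed and $[\om](\alpha)=c_1(M)(\alpha)=0$. Can the area of a smooth Hamiltonian stationary representative of $\alpha$ be arbitrarily close to the infimum of the area over all Lagrangian representatives?
\end{oq}

Section 2 fixes the notation and constructs the rigid family of tori. Section 3 constructs the necks, and Section 4 proves Theorem \ref{th1}. Corollary \ref{co1} and Theorem \ref{th2} are proved in Section 5. Three auxiliary lemmas are collected in the Appendix.

\section{Notation and preliminary results}
\subsection{Notation}

We use $\om=g(J\cdot,\cdot)$. For a function $h$ we set
\[
X_h:=J\nabla h,\qquad \cD h:=\tfrac12 L_{X_h}g .
\]
The field $X_h$ depends only on $h$ and $\om$. The {\bf defect} of a Lagrangian surface $\Sigma$ is the measure $\cR:=\operatorname{div}\sigma\,dA$. On an oriented surface we identify it with the two-form $d*\sigma$. It does not change when $g$ is multiplied by a constant. For compact $\Sigma$ with outer conormal $\nu$, the first variation formula reads
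\begin{equation}\label{FV}
\int_\Sigma \operatorname{tr}_\Sigma\cD h\,dA=\int_\Sigma h\,\cR+\int_{\p\Sigma}\big(g(X_h,\nu)-h\,\sigma(\nu)\big).
\end{equation}

The index $0$ on $g,\om,\cD$ refers to $\C^2$, and $B_r$ is the open ball of radius $r$ about the origin. Let $G:=U(2)\ltimes\C^2$ and $\fg:=\ker\cD_0$. This is the $9$-dimensional space of sums of a real affine function and a Hermitian form. The second derivatives of a vector field $X$ are linear combinations of the first derivatives of $L_Xg_0$. Hence, on any fixed ball,
\begin{equation}\label{finite}
\operatorname{dist}_{C^3}(h,\fg)\le C\|\cD_0h\|_{C^1}.
\end{equation}

\subsection{Two forms of the equation}

{\bf Graphs.} For a closed immersed Lagrangian $S$ we use a Weinstein neighbourhood whose fibres are orthogonal to $S$, and call $\pi$ the projection onto $S$. Let $\cR_S(u)$ be the defect of the graph of $du$, pushed forward by $\pi$ and identified with a function. The flow of $\psi\circ\pi$ translates the fibres by $d\psi$. So, by \eqref{FV}, $\cR_S$ is the Euler--Lagrange operator of the area of the graph. It therefore has the form
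\[
\cR_S(u)=\nabla^*\nabla^*a_2(y,du,\nabla du)+\nabla^*a_1(y,du,\nabla du)
\]
with $a_1,a_2$ smooth. Write $\cR_S(u)=\cR_S(0)+\cL_Su+Q_S(u)$. The linear operator $\cL_S$ is self-adjoint with principal part $\Delta^2$. If $\|du\|_{C^1}$ is small, Moser's inequalities give
\begin{equation}\label{Q}
\|Q_S(u)\|_{H^{k-4}}\le C\|du\|_{C^1}\|u\|_{H^k},\qquad k=2,\ 10 .
\end{equation}

A {\it product torus} is the image of $\{|z_1|=r_1,\ |z_2|=r_2\}$ under an element of $G$. It is a {\it unit torus} if $r_1=r_2=1$. For $S\subset\C^2$ put $K_S:=\fg|_S$. We use Oh's theorem (\cite[Theorem IV]{Oh}, see also \cite[Section 2.3]{JLS}): {\it a product torus $T$ is Hamiltonian stationary and $\ker\cL_T=K_T$.} In angular coordinates $(s,t)$, the space $K_T$ is spanned by $1$ and the sines and cosines of $s$, $t$ and $s-t$.

\medskip\noindent
{\bf Conformal maps.} Let $\Omega$ be a local $(2,0)$-form of modulus one on unitary frames, and write $\nabla\Omega=-i\beta\otimes\Omega$ with $\beta$ real. An oriented Lagrangian surface has an angle $\theta$ defined by $f^*\Omega=e^{i\theta}dA$. Differentiating this identity gives $\sigma=d\theta+f^*\beta$.

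Define $N(x,\theta)\in\operatorname{End}(T_xM)$ by $g(NV,W)=\operatorname{Re}(e^{-i\theta}\Omega(V,W))$. In a unitary frame in which $\Omega=dz_1\wedge dz_2$,
\[
N(x,\theta)(V_1,V_2)=e^{i\theta}(-\overline V_2,\overline V_1).
\]
Thus $N$ is an orthogonal complex structure, $NJ=-JN$, and $\om(NV,W)=\om(V,NW)$. Its complex lines are the oriented Lagrangian planes of angle $\theta$. Consequently an immersion $f(s,t)$ is conformal and Lagrangian with angle $\theta$ exactly when the first of the following identities holds (compare \cite{HR}), and the second then gives its defect:
\begin{equation}\label{conf}
\p_tf=N(f,\theta)\,\p_sf,\qquad \cR=d*(d\theta+f^*\beta).
\end{equation}

\subsection{A rigid family of tori}

Let $P,P'$ be transverse Lagrangian planes. There are an orthonormal basis $v_1,v_2$ of $P'$ and unique angles $0<\alpha_1\le\alpha_2<\pi$ such that $e^{i\alpha_1}v_1,e^{i\alpha_2}v_2$ span $P$. We write
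\[
P\succ P'\quad\text{if }\ \alpha_1+\alpha_2>\pi .
\]
This is an open condition. The pair is {\it generic} if it is transverse, $\alpha_1\ne\alpha_2$ and $\alpha_1+\alpha_2\ne\pi$. Exchanging the planes replaces the angles by their supplements, so in a generic pair exactly one of $P\succ P'$ and $P'\succ P$ holds. For two surfaces through $x$, ``$S\succ S'$ at $x$'' refers to their tangent planes.

\begin{Dfi}
A family of product tori and affine Lagrangian planes is {\bf generic} if each torus meets every other member only in generic pairs of tangent planes, and no three members have a common point.

An intersection point $x_e$ of a torus with another member is a {\bf node}. Its two sheets are labelled so that $S_e^+\succ S_e^-$. The {\bf jump} at $e$ of a family of functions $\bh=(h_S)$ is
\[
[\bh]_e:=h_{S_e^+}(x_e)-h_{S_e^-}(x_e).
\]
A finite generic family of tori is {\bf rigid} if every $\bh\in\bigoplus_TK_T$ with $[\bh]_e\le0$ at all nodes is the restriction of a single element of $\fg$.
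\end{Dfi}

The union of a rigid family is connected. Otherwise the families with zero jumps would form a space of dimension at least $14>\dim\fg$.

The group $G$ acts transitively on the pairs formed by a point and a Lagrangian plane, and the planes that are not generic with respect to a given plane form a set of positive codimension. By Sard's theorem, if $\mathcal A$ is a finite generic family and $\cB$ is a finite generic family of tori, then
\begin{equation}\label{sard}
\mathcal A\cup\phi(\cB)\ \text{ is generic for almost every }\phi\in G .
\end{equation}

\begin{Dfi}
A family of tori $\cB$ {\bf pins} a torus or plane $S$ if there are finitely many points $x_j\in S\cap T_j$, with $T_j\in\cB$, such that:
\begin{enumerate}
\item at $x_j$ either $S\succ T_j$, in which case we put $\varsigma_j=1$, or $T_j\succ S$, in which case we put $\varsigma_j=-1$;
\item the only $h\in K_S$ with $\varsigma_jh(x_j)\le0$ for all $j$ is $h=0$.
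\end{enumerate}
\end{Dfi}

Writing $a_+=\max(a,0)$, the second condition is equivalent to
\begin{equation}\label{pin}
\|h\|\le C\sum_j\big(\varsigma_jh(x_j)\big)_+\qquad\forall h\in K_S .
\end{equation}
It is therefore stable under small perturbations of $S$ and the $T_j$.

Let $\cF$ be the compact set of all unit tori and affine Lagrangian planes that meet $\overline{B_{10}}$. For $S\in\cF$ we use on $K_S$ the supremum norm over $S\cap B_{20}$.

\begin{lem}[\textbf{The building block}]\label{block}
There is a rigid family $\cB\subset\cF$ of unit tori that pins every $S\in\cF$, and such that no nonzero element of $\fg$ vanishes on all the tori of $\cB$ that meet $B_1$.
\end{lem}

\begin{proof}
By \eqref{sard} there are unit tori $T_1,T_2,\dots$ meeting $B_{10}$, dense among the tori of $\cF$, such that every $\cB_n:=\{T_1,\dots,T_n\}$ is generic. Their union is dense in $B_1$, so $\cB_n$ has the last property of the statement for large $n$.
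\medskip

\textbf{Claim 1:} some $\cB_{n_0}$ pins every $S\in\cF$, with a uniform constant in \eqref{pin}.

\begin{proof}[Proof of Claim 1]
Let $S\in\cF$ and $x\in S\cap\overline{B_{10}}$. Every Lagrangian plane at $x$ is tangent to a unit torus. The planes $P$ with $P\succ T_xS$ form a nonempty open set, and so do those with $T_xS\succ P$. Hence there are two unit tori through $x$, one for each sign, that meet the open ball $B_{10}$. Small translations give two such tori through every point of $S$ near $x$.

The elements of $K_S$ are analytic, so they are determined by their values at finitely many of these points. The corresponding tori pin $S$. By stability we may replace them by members of the sequence, and they then pin a neighbourhood of $S$ in $\cF$. The claim follows by compactness.
\end{proof}

\textbf{Claim 2:} let $h_T\in K_T$ be a bounded family indexed by all the unit tori that meet $B_{10}$. Assume that $h_T(x)\le h_{T'}(x)$ whenever $T\succ T'$ at $x$. Then the family is the restriction of an element of $\fg$.

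\begin{proof}[Proof of Claim 2]
Every Lagrangian plane $P$ belongs to the cycle
\[
P\succ e^{4\pi i/3}P\succ e^{2\pi i/3}P\succ P .
\]
Let $x\in B_{10}$. As $\succ$ is open, $h_T(x)=h_{T'}(x)$ whenever $T,T'$ pass through $x$ with nearby tangent planes. The Lagrangian Grassmannian is connected, so $h(x):=h_T(x)$ does not depend on $T\ni x$.

Every unit circle in a complex line lies on a unit torus, and any two nearby points lie on such a circle. Thus $h$ is Lipschitz. Moreover $(h\circ\gamma)'''+(h\circ\gamma)'=0$ for every arc $\gamma\subset B_{10}$ of such a circle, parametrized by arclength. The mollifications of $h$ have the same property on smaller balls. For a smooth function it reads
\[
\nabla^3h(v,v,v)+3\nabla^2h(v,Jv)=0\qquad\text{for }|v|=1 .
\]
Replacing $v$ by $-v$ shows that both terms vanish, which means that the function lies in $\fg$. Hence $h\in\fg$, and $h_T=h|_T$ by analyticity.
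\end{proof}

Suppose that $\cB_n$ fails to be rigid for arbitrarily large $n$. Let $\bh^n$ be a family on $\cB_n$ that has nonpositive jumps and does not come from $\fg$. Subtract an element of $\fg$ so that its restriction to $\cB_{n_0}$ is orthogonal to the image of $\fg$. By Claim 1,
\[
\|h^n_T\|\le C\max_{T'\in\cB_{n_0}}\|h^n_{T'}\|\qquad\forall\, T\in\cB_n .
\]
The maximum is therefore nonzero, and we normalize it to be $1$.

A diagonal subsequence converges to a bounded family $(h_{T_i})_{i\ge1}$ with nonpositive jumps. For any other unit torus $T$ meeting $B_{10}$, let $h_T$ be a limit of $h_{T_i}$ along some sequence $T_i\to T$. Transverse intersections and the relation $\succ$ are stable, so Claim 2 applies and the family comes from $\fg$. But on $\cB_{n_0}$ it is nonzero and orthogonal to the image of $\fg$, a contradiction. We take $\cB=\cB_n$ with $n$ large.
\end{proof}

\section{Necks with a prescribed flux}

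Fix a compact set of generic pairs $P^+\succ P^-$ of planes through $0\in\C^2$. The constants in this section depend only on this set. An {\bf $\eta$-datum} consists of:
\begin{itemize}
\item a K\"ahler metric $g$ on $B_{10}$ with K\"ahler form $\om_0$ and $\|g-g_0\|_{C^{20}}\le\eta$;
\item two Darboux systems $(y^\pm,p^\pm)$ on $B_{10}$, which are $\eta$-close in $C^{20}$ to unitary linear coordinates in which $P^\pm=\{p^\pm=0\}$;
\item functions $u^\pm$ on $\{|y|\le6\}$ with $\|du^\pm\|_{H^9}\le\eta$, and orientations of the two discs $D^\pm:=\{p^\pm=du^\pm(y^\pm)\}$.
\end{itemize}
For small $\eta$ the discs meet at a single point $x_0$. They need not be stationary. Their defects $\varrho^\pm$, seen as two-forms in the variable $y$, are $O(\eta)$ in $H^6\subset C^4$.

Let $\theta_0^\pm$ be the Lagrangian angles of $D^\pm$ at $x_0$, lifted so that $\delta:=\theta_0^+-\theta_0^-\in(0,2\pi)$. Depending on the orientations, either
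\[
\delta=\alpha_1+\alpha_2-\pi<\pi\qquad\text{or}\qquad\delta=\alpha_1+\alpha_2>\pi ,
\]
where $\alpha_1,\alpha_2$ are the angles between the tangent planes at $x_0$.

\begin{Prop}\label{neck}
There are $\eta,c_0,C>0$ with the following property. Given an $\eta$-datum and $c\in(0,c_0]$, put $\ell:=\delta/c$. Then there is an oriented immersed Lagrangian annulus $A\subset B_{10}$, cut by a circle $\Gamma$ into two annuli $A^\pm$, such that:
\begin{enumerate}
\item[(i)] $A^\pm$ is the union of an inner part, on which $|y^\pm|\le2$, and the graph of $d(u^\pm+w^\pm)$ over $\{2\le|y|\le6\}$, oriented like $D^\pm$. Here $w^\pm=0$ for $|y|\ge3$ and $\|w^\pm\|_{H^{10}}\le Cc$.
\item[(ii)] The defect of $A^\pm$ is $\zeta^\pm\,(y^\pm)^*(\varrho^\pm+E^\pm)$. The form $E^\pm$ is supported in $\{2\le|y|\le3\}$ and $\|E^\pm\|_{H^6}\le Cc$. The function $\zeta^\pm$ takes values in $[0,1]$ and equals $1$ outside a collar of $\Gamma$ of area at most $Ce^{-\ell}$.
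\item[(iii)] For every Lipschitz function $W$ on the bundle of oriented two-planes,
\[
\Big|\int_{A^\pm}W\,dA-\int_{D^\pm}W\,dA\Big|\le Cc\,\|W\|_{C^{0,1}} .
\]
\item[(iv)] The contribution of $\Gamma$ to the boundary term of \eqref{FV} for $A^\pm$ is
\[
\pm2\pi c\,h(x_0)+O(e^{-\ell/4})\|h\|_{C^1}.
\]
\item[(v)] If $h=\psi\circ y^\pm$, then
\[
\Big|\int\psi E^\pm\pm2\pi c\,h(x_0)\Big|\le Cc\,\|\cD h\|_{C^1}+Ce^{-\ell/4}\|h\|_{C^1}.
\]
\item[(vi)] If $\delta<\pi$, then $A$ is embedded.
\end{enumerate}
The forms $E^\pm$ and the defect measures of $A^\pm$ depend continuously on $(u^+,u^-,c)$ for the weak topologies.
\end{Prop}

\begin{proof}
Translate $x_0$ to $0$. Multiplication by $i$ will mean $J(0)$. Choose $\Omega$ close to $dz_1\wedge dz_2$, so that $\beta$ and $\p_xN$ are $O(\eta)$. In this proof $O(\eta)$ stands for any bound that tends to zero with $\eta$.
\medskip

\textbf{Step 1: the equations.} Parametrize $D^\pm\cap\{|y^\pm|\le5\}$ conformally and positively by the unit disc, sending $0$ to $0$. Fix the rotation by requiring that the $y^\pm$-component of the first partial derivative at $0$ point along the first axis. These maps are $C^7$-close to linear ones. In the variable $e^{s+it}$, $s\le0$, the maps and their angles are
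\[
f^\pm=e^sV^\pm(t)+q^\pm,\qquad q^\pm=O(\eta e^{2s}),\qquad\theta^\pm=\theta_0^\pm+O(\eta e^s),
\]
where $(V^\pm)'=N(0,\theta_0^\pm)V^\pm$. The same bounds hold for five derivatives.

On the cylinder $[-\ell,0]\times\R/2\pi\Z$ set
\[
(s_+,t_+):=(s,t),\qquad(s_-,t_-):=(-\ell-s,\ \tau-t),\qquad\rho:=e^{s_+}+e^{s_-},
\]
where $\tau\in\R/2\pi\Z$ will be chosen later. Quantities with an index $\pm$ are evaluated at $(s_\pm,t_\pm)$. Let $\Gamma:=\{s=-\ell/2\}$ and $\zeta^\pm:=\zeta(s_\pm+\ell/2)$, where $\zeta$ is a cut-off equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. We solve
\begin{equation}\label{sys}
\p_tf-N(f,\theta)\p_sf=0,\qquad d*(d\theta+f^*\beta)-\sum_\pm\zeta^\pm\,(y^\pm\circ f)^*\varrho^\pm=0 .
\end{equation}
Let $C^{k,1/2}_\mu$ be the space whose norm is the supremum of $\rho^{-\mu}$ times the $C^{k,1/2}$ norm on subcylinders of length one. Corrections to $(f,\theta)$ and errors in \eqref{sys} are measured respectively in
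\[
\mathcal X:=C^{2,1/2}_{3/2}\times C^{2,1/2}_{1/2}\qquad\text{and}\qquad\mathcal Y:=C^{1,1/2}_{3/2}\times C^{0,1/2}_{1/2}.
\]

\textbf{Step 2: the approximate solution.} Put
\[
\kappa:=\sqrt{1-c^2/4},\qquad\gamma_c(s):=(\kappa-ic/2)^{1/2}\,e^{(\kappa+ic/2)s}.
\]
Then $\gamma_c=e^{ics}\,\overline{\gamma_c'}$. Hence the spiral $\gamma_{\pm c}(s)V^\pm(t)$ solves $\p_tf=N(0,\theta_0^\pm\pm cs)\p_sf$ exactly. Since $c^2\ell\le Cc$, on $[-\ell,0]$ we have $\gamma_c=e^{s+ics/2}(1+O(c))$ and $\p_c\gamma_c=O((1+|s|)e^s)$. Define
\[
F^\pm:=\gamma_{\pm c}V^\pm+q^\pm,\qquad\Theta^\pm:=\theta^\pm\pm cs_\pm,\qquad F:=F^++F^-,
\]
\[
\Theta:=\Theta^++(\theta^--\theta_0^-)=\Theta^-+(\theta^+-\theta_0^+).
\]
The last equality holds because $c\ell=\delta$.
\medskip

\textbf{Claim 1:} the error of $(F,\Theta)$ in \eqref{sys}, and its derivative in $\tau$, are $O(c)$ in $\mathcal Y$.

\begin{proof}[Proof of Claim 1]
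First consider $(F^+,\Theta^+)$ alone, with the source $(y^+\circ F^+)^*\varrho^+$ and no cut-off. For $c=0$ it is an exact solution by \eqref{conf}. Its error in the first equation is
\[
\big(\p_tq^+-N(F^+,\Theta^+)\p_sq^+\big)+\big(N(0,\theta_0^++cs)-N(F^+,\Theta^+)\big)\p_s(\gamma_cV^+).
\]
The derivative of this expression in $c$ is $O((1+|s|)e^{2s})$. Since $cs$ is harmonic, the derivative in $c$ of the second error is $O((1+|s|)e^s)$. Integrating from $0$ to $c$, the two errors are $O(ce^{3s/2})$ and $O(ce^{s/2})$. The other sheet is treated in the same way.

Next, $(F,\Theta)-(F^\pm,\Theta^\pm)=O(e^{s_\mp})$ and $dF^\pm=O(e^{s_\pm})$. So the terms produced by adding the two sheets are $O(e^{s_++s_-})=O(e^{-\ell})$. The terms produced by the cut-offs are also $O(e^{-\ell})$, since the sources are $O(e^{2s_\pm})$. As $\rho\ge e^{-\ell/2}$, all these terms have norm $O(e^{-\ell/4})\le Cc$ in $\mathcal Y$. Derivatives in $s,t,\tau$ obey the same bounds.
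\end{proof}

\textbf{Step 3: the exact solution.} Write $f=F+e^{ics/2}v$ and $\theta=\Theta+\vartheta$, and multiply the first equation by $e^{-ics/2}$. Let $N_0:=N(0,\theta_0^+)$. Since $N_0$ is antilinear,
\[
e^{-ics/2}N(0,\theta_0^++cs)\,e^{ics/2}=N_0 .
\]
Hence the left side of \eqref{sys} is the sum of the error of Claim 1, the linear term
\[
\mathcal P(v,\vartheta):=\big(\p_tv-N_0\p_sv-Z\vartheta,\ \Delta\vartheta\big),\qquad Z:=e^{-ics/2}\,\p_\theta N(F,\Theta)\,\p_sF=O(\rho),
\]
and a remainder. The remainder vanishes at $0$. On the ball of radius $R\ll1$ in $\mathcal X$ it is Lipschitz into $\mathcal Y$, with constant $O(\eta+c+R)$.

The operator $\mathcal P$ has a right inverse bounded independently of $\ell$. Indeed $3/2$ and $1/2$ are not integers. So on $\R\times S^1$ the Cauchy--Riemann operator $\p_t-N_0\p_s$ is an isomorphism between the H\"older spaces with weight $e^{3s_\pm/2}$, and $\Delta$ is an isomorphism between those with weight $e^{s_\pm/2}$. Given a right side, extend it slightly beyond the two ends and split it by a cut-off near $\Gamma$. On the support of the two pieces $\rho$ is comparable to $e^{s_+}$ and $e^{s_-}$ respectively. Invert each piece with its own weight and add the results. We do this first for $\vartheta$ and then for $v$.

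For small $\eta$ and $c$, the contraction principle now gives a solution with $\|(v,\vartheta)\|_{\mathcal X}\le Cc$. Differentiating the fixed point equation gives the same bound for $\p_\tau(v,\vartheta)$. In particular
\begin{equation}\label{exp}
f=e^{ics/2}\big(e^{s_+}V^++e^{s_-}e^{i\delta/2}V^-\big)+O(c\rho+\eta\rho^2)
\end{equation}
in $C^1$, and this expansion may be differentiated in $\tau$.

The planes containing $V^+$ and $e^{i\delta/2}V^-$ both have angle $\theta_0^+$, so they are complex lines for $N_0$. They are distinct because $\alpha_1\ne\alpha_2$, and hence transverse. Thus $|f|$ and $|\p_sf|$ are comparable to $\rho$, and $f$ is a Lagrangian immersion by \eqref{conf}.
\medskip

\textbf{Step 4: exactness and cut-off.} Put $V_1:=V^+(0)$ and $V_2:=e^{i\delta/2}V^-(0)$. By \eqref{exp}, on $\Gamma$ we have
\[
e^{\ell/2}e^{i\delta/4}f=e^{tN_0}V_1+e^{(\tau-t)N_0}V_2+O(c).
\]
Using $\om(N_0\,\cdot,\cdot)=\om(\cdot,N_0\,\cdot)$, the Liouville period of $\Gamma$ satisfies
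\[
\frac{e^{\ell}}2\int_\Gamma\om(f,\p_tf)\,dt=-2\pi\,\om\big(N_0V_1,e^{\tau N_0}V_2\big)+O(c)
\]
in $C^1$ as a function of $\tau$. By transversality the main term is a nonzero linear combination of $\cos\tau$ and $\sin\tau$. So the period has exactly one zero with positive derivative, and we take $\tau$ to be this zero.

Over $\{1\le|y^\pm|\le4\}$ the half $\{s_\pm\ge-\ell/2\}$ is then the graph of an exact form $d(u^\pm+\tilde w^\pm)$. We normalize $\tilde w^\pm$ to have mean zero, so that $\|\tilde w^\pm\|_{C^3}\le Cc$. By \eqref{sys}, the graphs of $d(u^\pm+\tilde w^\pm)$ and $du^\pm$ have the same defect $\varrho^\pm\in H^6$. Interior regularity bounds $\tilde w^\pm$ in $H^{10}$ on smaller annuli. Subtracting the two equations gives a homogeneous linear elliptic equation for $\tilde w^\pm$, in double divergence form, with coefficients bounded in $H^8$. Hence $\|\tilde w^\pm\|_{H^{10}}\le Cc$ on $\{3/2\le|y|\le7/2\}$.

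Let $w^\pm$ be $\tilde w^\pm$ times a fixed cut-off that equals $1$ near $\{|y|\le2\}$ and $0$ on $\{|y|\ge3\}$. Over $\{|y^\pm|\ge2\}$ we use the graph of $d(u^\pm+w^\pm)$. This defines $A$ and proves (i) and (ii).

Each choice made so far is unique, and the right inverse depends continuously on the parameters. The continuity statement therefore follows from the uniform bounds and the Arzel\`a--Ascoli theorem.
\medskip

\textbf{Step 5: proof of (iii)--(v).} We treat $A^+$. For $s\ge-\ell/2$,
\[
|f-f^+|+|df-df^+|\le Cc(1+|s|)e^s+Ce^{-\ell-s}.
\]
The area integrands in (iii) differ by at most $Ce^s\|W\|_{C^{0,1}}$ times this quantity, and the integral is $O(c+\ell e^{-\ell})\|W\|_{C^{0,1}}$. The part $\{s\le-\ell/2\}$ of $D^+$ has area $O(e^{-\ell})$, and the cut-off contributes $O(c)$. This proves (iii).

On $\Gamma$ we have $|f|+|df|\le Ce^{-\ell/2}$ and $\sigma(\p_s)=c+O(e^{-\ell/4})$. The outer conormal of $A^\pm$ points along $\mp\p_s$. This proves (iv).

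For (v), apply \eqref{FV} to $A^+$ and to $D^+$ and subtract. The outer boundary terms cancel. By (iii) the left sides differ by $O(c)\|\cD h\|_{C^1}$. Outside a disc of radius $Ce^{-\ell/2}$ the map $y^+|_{A^+}$ has degree one, so (ii) gives
\[
\int_{A^+}h\,\cR-\int_{D^+}h\,\cR=\int\psi E^++O(e^{-\ell})\|h\|_{C^0}.
\]
Now (v) follows from (iv).
\medskip

\textbf{Step 6: embeddedness.} Let $\delta<\pi$. Each graphical part is disjoint from the other half of $A$, so it suffices to prove that $f$ is injective. If this fails, there is a sequence with $\eta,c\to0$ and pairs of distinct points $m,m'$ with $f(m)=f(m')$. Then $\rho(m)$ and $\rho(m')$ are comparable.

Suppose $|s(m)-s(m')|$ stays bounded. By \eqref{exp}, after a translation in $s$ the maps $f/\rho(m)$ subconverge in $C^1$, up to a constant phase, to
\[
a\,e^sV^++b\,e^{-s}e^{i\delta/2}V^-,\qquad a,b\ge0,\quad a+b=1 .
\]
This map is an embedding, a contradiction.

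Otherwise $m$ and $m'$ lie in different halves, say $+$ and $-$, and their distances to $\Gamma$ tend to infinity. By \eqref{exp}, the limits of the planes $e^{ics_+(m)/2}\,T_0D^+$ and $e^{-ics_-(m')/2}\,T_0D^-$ share a nonzero vector. But $c(s_+(m)+s_-(m'))/2\in[-\delta/2,0]$. So the angles between these two planes are $\alpha_j-\lambda\delta/2$ for some $\lambda\in[0,1]$. For $\lambda=0$ they are $\alpha_1,\alpha_2$, and for $\lambda=1$ they are $\frac\pi2\pm\frac{\alpha_1-\alpha_2}2$. Hence they lie in $(0,\pi)$ for every $\lambda$, and the planes are transverse. This is again a contradiction.
\end{proof}

\section{Proof of Theorem \ref{th1}}

In case a), after an arbitrarily small Lagrangian perturbation, we may assume that $L$ has only transverse double points. They will not be modified.

Let $\fk:=\{h\in C^\infty(M):\cD h=0\}$. Exhaust $M$ by connected, relatively compact, smooth domains $U$ containing $L$, with $U=M$ if $M$ is compact. On each of them $\ker\cD$ is finite dimensional, and restriction to a smaller domain is injective. The dimensions therefore stabilize. We fix $U$ so large that every solution of $\cD h=0$ on $U$ comes from $\fk$.

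For every small $\ep>0$ we construct a surface $\Sigma$. Constants are independent of $\ep$. {\it Unless stated otherwise, distances, norms and $\cD$ refer to the rescaled metric $g_\ep:=\ep^{-2}g$.}

\subsection{The framework of tori}

Let $\{x_a\}$ be a maximal $1$-separated subset of $\overline U$. Write $a\sim b$ if $0<d(x_a,x_b)\le3$. This defines a connected graph of bounded degree.

Applying Moser's argument to holomorphic normal coordinates gives Darboux charts in which $g=g_0+O(|z|^2)$. After rescaling, we obtain at each $x_a$ a Darboux chart for $\ep^{-2}\om$ in which
\begin{equation}\label{flat}
g_\ep-g_0=O(\ep^2)\quad\text{in every $C^k$, on bounded sets.}
\end{equation}
In this chart we place the {\it block} $\cB_a:=\phi_a(\cB)\subset B_{14}$. Here $\cB$ is given by Lemma \ref{block}, $\phi_a\in G$ and $|\phi_a(0)|\le1$. The tori of $\cB_a$ are Lagrangian in $M$.

A {\it limit configuration} is a smooth limit on bounded sets, along a sequence $\ep\to0$, of the blocks and $L$ read in one of these charts. The transition maps subconverge to elements of $G$. So a limit configuration consists of copies of $\cB$ and at most two Lagrangian planes, which are transverse if there are two.

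\begin{lem}[\textbf{Uniform genericity}]\label{generic}
The $\phi_a$ can be chosen so that every limit configuration is generic.
\end{lem}

\begin{proof}
Colour the points $x_a$ with a fixed number of colours, so that points of the same colour are at distance at least $100$. Suppose that the blocks of the first $j$ colours have been placed for all small $\ep$, and that the limit configurations formed by them and by $L$ are generic.

From these limits keep only the members that meet $B_{40}$. The closure $\mathcal C$ of the resulting set of finite families is compact and consists of generic families. By \eqref{sard} and the openness of genericity, $\mathcal C$ is a finite union of compact sets $\mathcal C_i$ with the following property: for some $\phi^i\in G$ with $|\phi^i(0)|\le1$, the family $\mathcal A\cup\phi^i(\cB)$ is generic for every $\mathcal A\in\mathcal C_i$.

Around each $x_a$ of colour $j+1$, the members already placed are $o(1)$-close to an element of some $\mathcal C_i$, uniformly in $a$. Put $\phi_a:=\phi^i$. The new blocks are far from each other, so the induction continues.
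\end{proof}

The nodes are the intersection points of a torus with another torus or with $L$. We denote these two sets by $I_0$ and $I_L$. Lemma \ref{generic} and compactness give the following facts, uniformly for small $\ep$:
\begin{itemize}
\item the nodes are separated from each other and from any third sheet;
\item the pairs of tangent planes at the nodes stay in a compact set of generic pairs;
\item outside any fixed neighbourhood of the nodes, each torus stays at a positive distance from the other tori and from $L$.
\end{itemize}
In particular each torus carries a bounded number of nodes, and $\#I_L\le C\ep^{-2}$.

Let $\eta$ be given by Proposition \ref{neck} for this compact set. Fix a small $r>0$, independent of $\ep$, with two properties. First, the balls of radius $20r$ about the nodes are disjoint and each meets only the two sheets through its centre. Second, after dilation by $1/r$, the metric and the Weinstein coordinates of these two sheets form an $\eta/2$-datum with $u^\pm=0$.

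In case a) we orient each torus arbitrarily, and use these orientations and that of $L$ at all nodes. In case b) we orient the two discs at each node so that $\delta<\pi$.

\subsection{Rigidity of the framework}

In the chart at $x_a$, on $B_{20}$ or $B_{30}$, \eqref{finite} and \eqref{flat} give
\begin{equation}\label{finite2}
\operatorname{dist}_{C^3}(h,\fg)\le C\|\cD h\|_{C^1}+C\ep^2\|dh\|_{C^2}.
\end{equation}
So the $L^2(B_{30})$-projection onto $\fg$ moves an element $h\in\fk$ by at most $C\ep^2\|dh\|_{C^2}$ in $C^3$. Let $\fg_a\subset C^\infty(\overline{B_{30}})$ be the sum of $\fk$ and the orthogonal complement in $\fg$ of the projection of $\fk$.

The space $\fg_a$ contains $\fk$, and in particular the constants, and it is $O(\ep^2)$-close to $\fg$ in $C^3$. Therefore the norms used below are uniformly equivalent on $\fg_a$, and likewise on $\fg_a/\R$. We denote them by $\|h\|$ and $\|dh\|$. We have $\cD h=0$ on $\fk$ and $\cD h=\frac12L_{X_h}(g_\ep-g_0)$ on $\fg$. Hence
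\begin{equation}\label{almost}
\|\cD h\|_{C^1}\le C\ep^2\|dh\|\qquad\text{for }h\in\fg_a\text{ and for }h\in\fg .
\end{equation}

By Lemma \ref{block}, $\fg$ injects into $\bigoplus_{T\in\cB}K_T$. Fix a subspace $Y\subset\bigoplus_{T\in\cB}\fg$ that restricts isomorphically onto a complement of the image. Our space of test functions is
\[
\cH:=\bigoplus_a(\fg_a\oplus Y).
\]
An element $\bh=(h_a,\xi_a)_a$ assigns to each torus $T\in\cB_a$ the function $h_T:=h_a+\xi_{a,T}$, where $\xi_a$ is transported by $\phi_a$. This function is defined on a ball containing $T$.

The space $\fk$ embeds in $\cH$ by $h_a=h$, $\xi_a=0$. Let $\lambda_a$ be a partition of unity on $\overline U$, with bounded derivatives, subordinate to the balls of radius $3/2$ about the $x_a$. Set
\[
\hat h:=\sum_a\lambda_ah_a,\qquad\cH_0:=\{\bh\in\cH:\ \hat h\perp\fk\text{ in }L^2(U)\},
\]
so that $\cH=\cH_0\oplus\fk$. Finally let
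\[
\cN(\bh):=\sum_a|\xi_a|+\sum_{a\sim b}\|h_a-h_b\|_{C^2(B_{20}(x_a))}.
\]

\begin{lem}[\textbf{Discrete Korn inequality}]\label{dk}
For small $\ep$, every $\bh\in\cH_0$ satisfies
\begin{equation}\label{dk1}
\sum_T\|\cD h_T\|_{C^0}\le C\ep\,\cN,\qquad\sum_T\|h_T\|_{C^1}\le C\ep^{-2}\cN,\qquad\sum_{T\cap L\ne\emptyset}\|h_T\|_{C^0}\le C\ep^{-8/5}\cN
\end{equation}
and
\begin{equation}\label{dk2}
\cN(\bh)\le C\sum_{e\in I_0}\big([\bh]_e\big)_+ .
\end{equation}
Inequality \eqref{dk2} remains true if each jump is evaluated at any point within distance $O(\ep^{1/4})$ of $x_e$.
\end{lem}

\begin{proof}
Let $\mathcal S:=\sum_a\|dh_a\|$. On $B_1(x_a)\cap U$, the $C^2$ norm of $\hat h-h_a$ is bounded by $C\sum_{b\sim a}\|h_a-h_b\|_{C^2}$. Together with \eqref{almost}, this gives $\int_U|\cD\hat h|\le C(\cN+\ep^2\mathcal S)$. In the original metric, Lemma \ref{korn} then yields
\begin{equation}\label{k1}
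\|\hat h\|_{W^{1,5/4}(U,g)}\le C\|\cD\hat h\|_{L^1(U,g)}\le C\ep^2(\cN+\ep^2\mathcal S).
\end{equation}
Each set $B_1(x_a)\cap U$ contains a ball of radius $1/4$. By the equivalence of norms on $\fg_a/\R$,
\[
\mathcal S\le C\cN+C\ep^{-3}\|d\hat h\|_{L^1(U,g)}\le C\ep^{-1}(\cN+\ep^2\mathcal S).
\]
For small $\ep$ the last term is absorbed, and we get
\begin{equation}\label{k2}
\ep^2\mathcal S\le C\ep\,\cN .
\end{equation}
With \eqref{almost}, this proves the first inequality of \eqref{dk1}.

In the same way, $\sum_a\|h_a\|\le C\cN+C\ep^{-4}\|\hat h\|_{L^1(U,g)}$, which gives the second inequality. The blocks that meet $L$ lie in a neighbourhood of $L$ of $g$-volume $O(\ep^2)$. By H\"older's inequality and \eqref{k1}, the sum over these blocks is at most
\[
C\cN+C\ep^{-4}(\ep^2)^{1/5}\|\hat h\|_{L^{5/4}(U,g)}\le C\ep^{-8/5}\cN .
\]

We turn to \eqref{dk2}. At a node between two tori of $\cB_a$ the function $h_a$ cancels from the jump. Since $\cB$ is rigid and $Y$ is a complement of $\fg$,
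\begin{equation}\label{k3}
|\xi_a|\le C\sum_{e\text{ within }\cB_a}([\bh]_e)_+ .
\end{equation}
This inequality is stable under small displacements of the points.

Now let $a\sim b$. For a node $e$ between $\cB_a$ and $\cB_b$, put $\varsigma_e=1$ if $S_e^+\in\cB_a$ and $\varsigma_e=-1$ otherwise. We claim that
\begin{equation}\label{k4}
\|h\|\le C\sum_e\big(\varsigma_eh(x_e)\big)_+\qquad\forall h\in\fg ,
\end{equation}
where the sum runs over these nodes, and that this also holds for the displaced points.

If not, there is a limit configuration in which some nonzero $h\in\fg$ satisfies $\varsigma_eh(x_e)\le0$ at all these nodes. Up to a motion, the limits of $\cB_a$ and $\cB_b$ are $\phi(\cB)$ and $\cB$, with $|\phi(0)|\le5$. If $T\in\cB$ meets $B_1$, then $\phi(T)\in\cF$. So $\phi(T)$ is pinned by $\cB$, and $h$ vanishes on it. By the last property in Lemma \ref{block}, $h=0$. This contradiction proves \eqref{k4}.

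Apply \eqref{finite2}, \eqref{almost} and \eqref{k4} to $h_a-h_b$. Since $\varsigma_e(h_a-h_b)(x_e)=[\bh]_e+O(|\xi_a|+|\xi_b|)$, we obtain
\[
\|h_a-h_b\|_{C^2}\le C\sum_e([\bh]_e)_++C(|\xi_a|+|\xi_b|)+C\ep^2(\|dh_a\|+\|dh_b\|).
\]
Sum over $a\sim b$, use \eqref{k3}, and absorb the last term by \eqref{k2}.
\end{proof}

\subsection{The unknowns and the necks on $L$}

The unknowns are a function $u_T$ on each torus, a function $u_L$ on $L$, and a number $c_e$ for each $e\in I_0$. The tori are treated in the rescaled charts. {\it For $L$ we use the original metric and symplectic form.} Let $\cK$ be the set of all $(u,c)$ such that
\[
u_T\perp K_T,\qquad\|u_T\|_{H^{10}}\le\ep^{1/4},\qquad\|u_L\|_{H^2}+\ep^8\|u_L\|_{H^{10}}\le\ep^{3/2},\qquad\ep^4\le c_e\le\ep^{1/3}.
\]
This set is convex and weakly compact.

By interpolation, $\|u_L\|_{H^s}\le C\ep^{7/2-s}$ for $2\le s\le10$. Hence
\[
\|u_L\|_{C^1}\le C\ep^{5/4},\qquad\|u_L\|_{C^2}\le C\ep^{1/4}.
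\]
In the dilated chart at a node, the graph of $du_L$ has potential $(r\ep)^{-2}u_L(r\ep\,\cdot)$. Its gradient is $O(\ep^{1/4})$. For $2\le k\le10$, its derivatives of order $k$ have $L^2$ norm at most $C\ep^{k-3}\|u_L\|_{H^k}\le C\ep^{1/2}$.

So at every node the two graphs define an $\eta$-datum. They meet at a point $x_e(u)$ within rescaled distance $C\ep^{1/4}$ of $x_e$. From now on, jumps are evaluated at $x_e(u)$. All our necks have $c\le\ep^{1/3}$, so $e^{-\ell/4}$ is smaller than any power of $\ep$.

For a torus $S$, or for $S=L$, let $E_S$ be the sum over the nodes on $S$ of the corresponding forms $E^\pm$ of Proposition \ref{neck}. Fix $\Lambda\in\R$ such that $\cL_L+\Lambda$ is invertible.

\begin{lem}[\textbf{Absorbing the defect of $L$}]\label{load}
There are weakly continuous functions $c_e(u)\in[\ep^4,C\ep^2]$, $e\in I_L$, for which
\[
\|\cR_L(0)-\Lambda u_L+E_L\|_{H^{-2}}+\ep^8\|E_L\|_{H^6}\le C\ep^2 .
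\]
\end{lem}

\begin{proof}
For $e\in I_L$ let $y_e:=\pi(x_e(u))\in L$. Put $\varsigma_e=\pm1$ if $L$ is the sheet $S_e^\pm$, and
\[
\mu:=2\pi\sum_{e\in I_L}\varsigma_ec_e\,\delta_{y_e},\qquad m:=(\cR_L(0)-\Lambda u_L)\,dA .
\]
The density of $m$ is bounded. We first arrange that
\begin{equation}\label{mu}
\|\mu-m\|_{H^{-2}}\le C\ep^2 .
\end{equation}

Divide $L$ into $O(\ep^{-2})$ cells of $g$-diameter at most $\ep$, such that the coordinate discs of radius $C\ep$ around them have bounded overlap. Every point of $L$ is within rescaled distance $1$ of some $x_a$. So in every limit configuration the corresponding plane is pinned by the limit of $\cB_a$. By compactness, \eqref{pin} holds with a uniform constant for the affine functions on each disc, with the supremum norm, the points $y_e$ in that disc and the signs $\varsigma_e$.

By Lemma \ref{dual}, for each cell there are weights in $[0,C\ep^2]$ at these points such that the signed point masses and the restriction of $m$ to the cell agree on affine functions. Add the weights over all cells, and add $\ep^4$ to each $c_e$. Then \eqref{mu} follows from Lemma \ref{moments} and $\#I_L\le C\ep^{-2}$.

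This choice was made for a fixed $u$. But $\delta_{y_e}\in H^{-2}$ depends continuously on $u$. So the same weights satisfy \eqref{mu}, with twice the constant, in a neighbourhood of $u$. The condition is convex in the weights, and a partition of unity gives continuous functions $c_e(u)$.

Next consider the measure $E_e+2\pi\varsigma_ec_e\delta_{y_e}$, where $E_e$ is the term of $E_L$ at the node $e$. Its mass is $O(\ep^2)$. Let $\psi$ be affine in a coordinate chart of $L$, with $\|\psi\|_{C^1}\le1$. Then $h=\psi\circ\pi$ is bounded in $C^3$ for the metric $g$. So $\|\cD h\|_{C^1}\le C\ep^2$ in the dilated chart. By Proposition \ref{neck} (v), the measure takes a value $O(\ep^4)$ on $\psi$. Lemma \ref{moments} now gives $\|E_L+\mu\|_{H^{-2}}\le C\ep^2$.

Finally, Proposition \ref{neck} (ii) and scaling give $\|E_e\|_{H^6(L)}\le Cc_e\ep^{-7}\le C\ep^{-5}$. The supports of the $E_e$ are disjoint, so $\|E_L\|_{H^6}\le C\ep^{-6}$.
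\end{proof}

\subsection{The fixed point}\label{fixed}

Given $(u,c)\in\cK$, take the graphs of all the $du_S$. At each node replace the two discs by the annulus of Proposition \ref{neck}, with parameter $c_e$ if $e\in I_0$ and $c_e(u)$ if $e\in I_L$. This gives a closed Lagrangian surface $\Sigma$. The circles $\Gamma$ cut it into pieces $\Sigma_T$ and $\Sigma_L$. Define a linear form on $\cH$ by
\[
\Phi(\bh):=\sum_T\int_{\Sigma_T}h_T\,\cR .
\]
We construct a set-valued map $(u,c)\mapsto\{(u',c')\}$ from $\cK$ to itself.

{\it The tori.} Let $\cL_T$ be the Euclidean linearized operator, let $\cR_T$ be computed with $g_\ep$, and let $\Pi_T$ be the projection onto $K_T^\perp$. Set
\[
u_T':=-\cL_T^{-1}\Pi_T\big(\cR_T(u_T)-\cL_Tu_T+E_T\big).
\]
By \eqref{flat}, \eqref{Q} and Proposition \ref{neck} (ii),
\[
\|u_T'\|_{H^{10}}\le C(\ep^2+\ep^{1/2}+\ep^{1/3})\le\ep^{1/4}.
\]

{\it The surface $L$.} Set
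\[
u_L':=-(\cL_L+\Lambda)^{-1}\big(\cR_L(0)-\Lambda u_L+E_L+Q_L(u_L)\big).
\]
By Lemma \ref{load} and \eqref{Q},
\[
\|u_L'\|_{H^2}+\ep^8\|u_L'\|_{H^{10}}\le C(\ep^2+\ep^{1/4}\ep^{3/2})\le\ep^{3/2}.
\]

{\it The fluxes.} Put $\Psi(\bh):=\Phi(\bh)+2\pi\sum_{e\in I_0}c_e[\bh]_e$. Apply \eqref{FV} and Proposition \ref{neck} (iv) to each $\Sigma_T$. The main terms at the nodes of $I_0$ cancel in $\Psi$, and what remains satisfies
\[
|\Psi(\bh)|\le C\sum_T\|\cD h_T\|_{C^0}+C\ep^2\sum_{T\cap L\ne\emptyset}\|h_T\|_{C^0}+C\ep^4\sum_T\|h_T\|_{C^1}.
\]
By Lemma \ref{dk}, for every $\bh\in\cH_0$,
\[
\Psi(\bh)-2\pi\ep^4\sum_{e\in I_0}[\bh]_e\ \le\ C\ep^{2/5}\cN(\bh)\ \le\ C\ep^{2/5}\sum_{e\in I_0}([\bh]_e)_+ .
\]
Since $2/5>1/3$, Lemma \ref{dual} provides numbers $c_e'\in[\ep^4,\ep^{1/3}]$ with
\begin{equation}\label{bal}
2\pi\sum_{e\in I_0}c_e'\,[\bh]_e=\Psi(\bh)\qquad\forall\,\bh\in\cH_0 .
\end{equation}

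We send $(u,c)$ to the set of all $(u',c')\in\cK$ with $u'$ as above and $c'$ satisfying \eqref{bal}. The values of this map are nonempty and convex. Its graph is closed, by the continuity statements in Proposition \ref{neck} and Lemma \ref{load}. The Kakutani--Fan--Glicksberg theorem \cite{Gl} states that such a map on a compact convex subset of a locally convex space has a fixed point. At a fixed point,
\begin{equation}\label{fp}
\cR_L(u_L)+E_L=0,\qquad\cR_T(u_T)+E_T=:k_T\in K_T,\qquad\Phi=0\ \text{ on }\cH_0 .
\end{equation}

\textbf{Claim:} at a fixed point, $k_T=0$ for every torus $T$.

\begin{proof}[Proof of the Claim]
By \eqref{fp} and Proposition \ref{neck} (ii), the defect of $\Sigma_L$ vanishes. The defect of $\Sigma_T$ is $\pi^*(k_T\,dA)$, multiplied by the cut-offs near its boundary.

For $h\in\fk$, formula \eqref{FV} on the closed surface $\Sigma$ gives $\Phi(h)=\int_\Sigma h\,\cR=0$. Hence $\Phi$ vanishes on all of $\cH=\cH_0\oplus\fk$.

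Fix $a$ and let $k:=\max_{T\in\cB_a}\|k_T\|$. The map $\fg\oplus Y\to\bigoplus_TK_T$ is an isomorphism, and $\fg_a$ is close to $\fg$. So there is $\bh\in\cH$, with only its $a$-component nonzero, such that $\|h_T\|_{C^1}\le Ck$ and $h_T|_T=k_T+O(\ep^2)k$ for $T\in\cB_a$. By Proposition \ref{neck} (ii) and (iii) and the smallness of $u_T$,
\[
0=\Phi(\bh)=\sum_{T\in\cB_a}\int_Tk_T^2\,dA+O(\ep^{1/4})\,k^2 .
\]
For small $\ep$ this forces $k=0$.
\end{proof}

Thus $\Sigma$ is a Hamiltonian stationary immersed surface. It is smooth, by bootstrapping in the elliptic system \eqref{conf}.

\subsection{Conclusion}

Each block is connected. Adjacent blocks intersect by \eqref{k4}, and every component of $L$ meets a block. Hence $\Sigma$ is connected. Its Euler characteristic is
\[
\chi(\Sigma)=\chi(L)-2\,\#(I_0\cup I_L),
\]
which tends to $-\infty$ as $\ep\to0$.

In case a) all the necks respect the chosen orientations. The tori and the surgeries lie in balls, so $[\Sigma]=[L]$ in $H_2(M,\Z)$.

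In case b) the same equality holds mod $2$. Each neck is embedded by Proposition \ref{neck} (vi). Away from the nodes the sheets were uniformly separated and have moved by $O(\ep^{1/4})$. So $\Sigma$ is embedded.

For the metric $g$, the surface $\Sigma$ passes within $C\ep$ of every point of $U$. Also $u_L\to0$ in $C^2$. By Proposition \ref{neck} (iii), the $O(\ep^{-2})$ necks on $L$ change the integral of a fixed Lipschitz function of the tangent plane by $O(\ep^{-2}\cdot\ep^2\cdot\ep^2)$. So $\Sigma_L\to L$ as varifolds.

To obtain the sequence $\Sigma_k$, let $U$ exhaust $M$, let the initial perturbation of $L$ tend to zero, and take $\ep$ small enough at each stage. This proves Theorem \ref{th1}.\hfill$\Box$

\section{Applications}
\subsection{Homology classes: proof of Corollary \ref{co1}}

If $f$ is a Lagrangian immersion of a closed oriented surface, then $f^*\om=0$ and $f^*TM\cong T\Sigma\otimes\C$. So $[\om]$ and $c_1(M)$ vanish on its class. Conversely, by the Gromov--Lees theorem, a class on which both vanish is represented by a Lagrangian immersion of a closed oriented surface \cite[Proposition 2.3 and Corollary 2.4]{SW}. Theorem \ref{th1} a) applies to this immersion.

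In any symplectic four-manifold, every mod $2$ class is represented by a closed embedded non-orientable Lagrangian surface \cite[Proposition 1.1]{DHL}. Theorem \ref{th1} b) applies to this surface.\hfill$\Box$

\subsection{Embedded surfaces in $\C^2$: proof of Theorem \ref{th2}}

Let $\cB'\supset\cB$ be a rigid family of product tori with $n>0$ nodes. Repeat Section \ref{fixed} with the Euclidean metric, the single block $\cB'$, and
\[
L=\emptyset,\qquad\fk=\fg,\qquad\cH=\fg\oplus Y,\qquad\cH_0=Y,
\]
where $Y$ is defined as before for $\cB'$. Now $\ep$ is only the small parameter in the definition of $\cK$. We have $\cD h_T=0$, and the only part of Lemma \ref{dk} that is needed is \eqref{k3}, which is the rigidity of $\cB'$.

We obtain a connected embedded Hamiltonian stationary surface with $\chi=-2n$. It is non-orientable, since a closed orientable embedded Lagrangian surface in $\C^2$ has $\chi=0$. It remains to realize every large even number $n$.

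Two transverse closed surfaces in $\C^2$ meet in an even number of points, so the number $n_\cB$ of nodes of $\cB$ is even. Choose a unit torus $T_0\in\cF$ such that $\cB\cup\{T_0\}$ is generic. It meets $\cB$ in an even number $n_0>0$ of points. Every product torus close to $T_0$ is pinned by $\cB$ and meets $\cB$ in $n_0$ points. Adding pinned tori to $\cB$ preserves rigidity, as long as the family remains generic.

Take disjoint concentric product tori close to $T_0$. Next to some of them, add their image under the flow of an element $h\in\fg$ for a very short time. On the torus in question we take
\[
h=\cos s+\cos t\qquad\text{or}\qquad h=\cos s+\cos t+\cos(s-t).
\]
These are Morse functions with $4$ and $6$ critical points. So the two tori of such a pair meet transversally in $4$ or $6$ points, and miss the other added tori. By \eqref{sard}, a further small perturbation makes the whole family generic.

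Suppose that $m$ tori are added in all, including $i$ pairs of the first kind and $j$ pairs of the second. Then
\[
n=n_\cB+mn_0+4i+6j,\qquad 2(i+j)\le m .
\]
For large $m$, the number $4i+6j$ takes every even value from $4$ to $n_0+2$. Hence all large even numbers $n$ occur.\hfill$\Box$

\section{Appendix: some auxiliary results}

\begin{lem}\label{dual}
Let $\Psi,\lambda_1,\dots,\lambda_n$ be linear forms on a finite dimensional real vector space, and let $A\ge0$. If $\Psi\le A\sum_j(\lambda_j)_+$, then $\Psi=\sum_jb_j\lambda_j$ for some $b_j\in[0,A]$.
\end{lem}

\begin{proof}
The set of these linear combinations is compact and convex, and its support function is $A\sum_j(\lambda_j)_+$. By the separation theorem it contains $\Psi$.
\end{proof}

\begin{lem}\label{korn}
Let $U$ be a connected, relatively compact, smooth domain in a K\"ahler surface. If $h\in C^\infty(\overline U)$ is $L^2$-orthogonal to the solutions of $\cD h'=0$ on $U$, then
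\[
\|h\|_{W^{1,5/4}(U)}\le C\|\cD h\|_{L^1(U)} .
\]
\end{lem}

\begin{proof}
We use the compactness theorem for fields of bounded deformation \cite[Chapter II]{Te}. On a bounded smooth domain of $\R^n$, a family of vector fields that is bounded in $L^1$, and whose symmetric gradients are bounded in $L^1$, is precompact in $L^q$ for $q<n/(n-1)$.

In a chart, the Euclidean symmetric gradient of the one-form $g(X,\cdot)$ differs from $\frac12L_Xg$ by a term of order zero. By a partition of unity, the theorem therefore holds on $U$ with $q=5/4<4/3$.

If the inequality fails, there are $h_j$ as in the statement with $\|h_j\|_{W^{1,5/4}}=1$ and $\cD h_j\to0$ in $L^1$. A subsequence of $X_{h_j}$ converges in $L^{5/4}$, so a subsequence of $h_j$ converges in $W^{1,5/4}$. The limit has norm one and solves $\cD h=0$ weakly, hence is smooth. It is then orthogonal to itself, a contradiction.
\end{proof}

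\begin{lem}\label{moments}
Let $L$ be a closed surface with a fixed finite atlas. Let $D_j$ be coordinate discs of radius comparable to $\ep$, with bounded overlap. Let $\nu_j$ be a signed measure on $D_j$ of mass $O(\ep^2)$, such that $|\nu_j(\psi)|\le C\ep^4\|\psi\|_{C^1}$ for affine $\psi$. Then $\|\sum_j\nu_j\|_{H^{-2}}\le C\ep^2$.
\end{lem}

\begin{proof}
Let $\psi\in H^2(L)$. Let $\psi_j$ be the affine function with the same mean value and mean gradient as $\psi$ on $D_j$. The scaled Poincar\'e and Sobolev inequalities give
\[
\|\psi_j\|_{C^1}\le C\ep^{-1}\|\psi\|_{H^1(D_j)},\qquad\sup_{D_j}|\psi-\psi_j|\le C\ep\,\|\psi\|_{H^2(D_j)} .
\]
Hence $|\nu_j(\psi)|\le C\ep^3\|\psi\|_{H^2(D_j)}$. There are $O(\ep^{-2})$ discs, and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AC} H. Anciaux, I. Castro, Construction of Hamiltonian-minimal Lagrangian submanifolds in complex Euclidean space, Results Math. 60 (2011), 325--349.
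\bibitem{Au} M. Audin, Fibr\'es normaux d'immersions en dimension double, points doubles d'immersions lagrangiennes et plongements totalement r\'eels, Comment. Math. Helv. 63 (1988).
\bibitem{BR} O. Biquard, Y. Rollin, Smoothing singular constant scalar curvature K\"ahler surfaces and minimal Lagrangians, Adv. Math. 285 (2015), 980--1024.
\bibitem{Bu1} A. Butscher, Regularizing a singular special Lagrangian variety, arXiv:math/0110053.
\bibitem{Bu2} A. Butscher, Equivariant gluing constructions of contact stationary Legendrian submanifolds of the $(2n+1)$-sphere, arXiv:math/0608275.
\bibitem{BC} A. Butscher, J. Corvino, Hamiltonian stationary tori in K\"ahler manifolds, arXiv:0811.2829.
\bibitem{DHL} B. Dai, C.-I. Ho, T.-J. Li, Non-orientable Lagrangian surfaces in rational 4-manifolds, arXiv:1902.08901.
\bibitem{GLO} F. Gaia, X. Li, G. Orriols, All stable Schoen--Wolfson cones are minimizing, arXiv:2611.27966.
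\bibitem{GOR} F. Gaia, G. Orriols, T. Rivi\`ere, A variational construction of Hamiltonian stationary surfaces with isolated Schoen--Wolfson conical singularities, arXiv:2311.15734.
\bibitem{GR} F. Gaia, T. Rivi\`ere, A variational approach to $S^1$-harmonic maps and applications, arXiv:2111.14769.
\bibitem{Gi} A. Givental, Lagrangian imbeddings of surfaces and unfolded Whitney umbrella, Funct. Anal. Appl. 20 (1986).
\bibitem{Gl} I. Glicksberg, A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points, Proc. Amer. Math. Soc. 3 (1952), 170--174.
\bibitem{HR} F. H\'elein, P. Romon, Weierstrass representation of Lagrangian surfaces in four-dimensional space using spinors and quaternions, Comment. Math. Helv. 75 (2000), 668--680.
\bibitem{Jo} D. Joyce, Special Lagrangian submanifolds with isolated conical singularities V. Survey and applications, arXiv:math/0303272.
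\bibitem{JLS} D. Joyce, Y.-I. Lee, R. Schoen, On the existence of Hamiltonian stationary Lagrangian submanifolds in symplectic manifolds, arXiv:0902.3338.
\bibitem{Ka} N. Kapouleas, Complete constant mean curvature surfaces in Euclidean three-space, Ann. of Math. 131 (1990), 239--330.
\bibitem{Le} D. A. Lee, Connected sums of special Lagrangian submanifolds, arXiv:math/0303224.
\bibitem{LR} E. Legendre, Y. Rollin, Hamiltonian stationary Lagrangian fibrations, arXiv:1606.05886.
\bibitem{Ne} S. Nemirovski, Lagrangian Klein bottles in $\R^{2n}$, Geom. Funct. Anal. 19 (2009).
\bibitem{Oh} Y.-G. Oh, Volume minimization of Lagrangian submanifolds under Hamiltonian deformations, Math. Z. 212 (1993), 175--192.
\bibitem{PR} A. Pigati, T. Rivi\`ere, A variational theory for the area of Legendrian surfaces, arXiv:2405.06955.
\bibitem{RW} B. Roth, W. Whiteley, Tensegrity frameworks, Trans. Amer. Math. Soc. 265 (1981), 419--446.
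\bibitem{SW} R. Schoen, J. Wolfson, Minimizing area among Lagrangian surfaces: the mapping problem, J. Differential Geom. 58 (2001), 1--86.
\bibitem{Sh} V. Shevchishin, Lagrangian embeddings of the Klein bottle and combinatorial properties of mapping class groups, Izv. Math. 73 (2009).
\bibitem{Te} R. Temam, Mathematical Problems in Plasticity, Gauthier-Villars, 1985.
\bibitem{Wo} J. Wolfson, Lagrangian homology classes without regular minimizers, J. Differential Geom. 71 (2005), 307--313.
\end{thebibliography}
\end{document}
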